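# Ampleness in stable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pillay proved that the theory of non-abelian free groups is 2-ample. Ould Houcine and Tent proved that non-abelian torsion-free hyperbolic groups, in the pure group language, are $n$-ample for all $n$. We prove that a stable structure is $n$-ample for all $n$ as soon as it interprets a group with an acylindrically hyperbolic quotient. This covers all stable expansions of free groups, and all non-trivial free products of stable groups other than the infinite dihedral group. It follows from a structure theorem for groups in stable theories that are not $n$-ample. We also show that every stable group that is not nilpotent-by-(finite exponent) is 2-ample.

## 1. Introduction

Throughout, $\operatorname{acl}$ is imaginary algebraic closure and $\downarrow$ is forking independence. We use Evans' form [Ev] of Pillay's definition [P3].

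**Definition.** A stable theory is *$n$-ample* if, possibly after naming parameters, there are tuples $a_0,\dots,a_n$ such that:

- **(A1)** $a_0$ forks with $a_n$ over $\emptyset$;
- **(A2)** $a_0\dots a_{i-1}\downarrow_{a_i}a_{i+1}\dots a_n$ for $1\le i<n$;
- **(A3)** $\operatorname{acl}(a_0)\cap\operatorname{acl}(a_1)=\operatorname{acl}(\emptyset)$;
- **(A4)** $\operatorname{acl}(a_0,\dots,a_{i-1},a_i)\cap\operatorname{acl}(a_0,\dots,a_{i-1},a_{i+1})=\operatorname{acl}(a_0,\dots,a_{i-1})$ for $1\le i<n$.

It is *ample* if it is $n$-ample for every $n\ge1$.

A stable theory is CM-trivial exactly when it is not 2-ample [P3]. The hierarchy is strict [BMZ, Te].

### Previous results

Sela proved that torsion-free hyperbolic groups are stable [S1]. Pillay [P4] showed that non-abelian free groups are 2-ample, using results announced by Bestvina and Feighn, and conjectured that they are not 3-ample.

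Ould Houcine and Tent [OT] refuted this conjecture: the theory of every non-abelian torsion-free hyperbolic group is ample. To my knowledge this is the strongest previous result in this direction. Sklinos [Sk] gave another proof for free groups. Both proofs use Sela's classification of imaginaries [S2], together with JSJ decompositions or pseudo-Anosov maps. They are tied to the pure group language. This is a real restriction, since ampleness does not in general pass to stable expansions: Evans' examples in [Ev] are reducts of one-based theories.

For general groups, Pillay [P1] proved that CM-trivial groups of finite Morley rank are nilpotent-by-finite. Wagner [W2] obtained the same conclusion for stable groups that are soluble or have enough regular types. Blossier, Martin-Pizarro and Wagner [BMW] proved a relative version in finite Lascar rank, and asked what can be said about groups that are merely stable.

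### New results

A group is *acylindrically hyperbolic* if it has a non-elementary acylindrical action on a Gromov hyperbolic space [Os].

**Theorem A.** *Let $M$ be a stable structure in any language, and let $G$ be a group interpretable in $M$. If the abstract group $G(M)$ has an acylindrically hyperbolic quotient, then $\operatorname{Th}(M)$ is ample.*

The quotient map need not be definable, and the group may have torsion or be infinitely generated. Theorem A contains the ampleness theorems of [P4, OT, Sk]. It also gives the following cases, which appear to be new.

1. Every stable expansion of a non-abelian free group, or of any non-elementary hyperbolic group, is ample.
2. If $G_1,G_2$ are non-trivial stable groups, not both of order 2, then $G_1*G_2$ is ample. This group is stable by [S3], and it acts acylindrically and non-elementarily on its Bass–Serre tree. Examples are $\mathrm{PSL}_2(\mathbb Z)$ and $\mathbb Q*\mathbb Q$.

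Theorem A follows from a statement about arbitrary stable groups. Say that a definable group $Q$ has *generically finite exponent* if the generic elements of its connected component $Q^0$ have finite order. Finite groups have this property.

**Theorem B.** *Let $M$ be a stable structure whose theory is not $n$-ample, and let $G$ be a group interpretable in $M$. Then $G$ has $M$-definable normal subgroups*
$$G=G_0\ge G_1\ge\dots\ge G_r\ge D$$
*such that:*

1. *$G_i/G_{i+1}$ has generically finite exponent for each $i<r$;*
2. *$G_r/D$ is abelian;*
3. *every element of $D$ is a product of $2n$ commutators of elements of $G$.*

For example, suppose that $G$ is also non-abelian and definably simple, with generic elements of infinite order. Then $D=G$, so $G$ has commutator width at most $2n$.

For $n=2$, the case treated in [P4], we obtain much more. Let $\operatorname{Fit}(G)$ be the subgroup generated by the nilpotent normal subgroups of $G$. In a stable group it is definable and nilpotent.

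**Theorem C.** *Let $G$ be a group interpretable in a CM-trivial stable theory.*

1. *If two connected type-definable subgroups $A_1,A_2\le G$ commute elementwise, then so do $A_1^g$ and $A_2$, for every $g\in G^0$.*
2. *$G/\operatorname{Fit}(G)$ has no infinite abelian subgroup, and it has finite exponent.*

*In particular, every stable group that is not nilpotent-by-(finite exponent) is 2-ample.*

No hypothesis on rank, regular types or solubility is needed. Infinite soluble groups and infinite groups of finite Morley rank have infinite abelian subgroups, so in those cases we recover the conclusion "nilpotent-by-finite". A CM-trivial stable group that is not nilpotent-by-finite would yield an infinite stable group with no infinite abelian subgroup. To my knowledge no such group is known.

### Method

We compute intersections of algebraic closures using stabilisers of types, so no description of imaginaries is needed. Our witness to ampleness is a random walk whose steps are commutators, an idea due to Sklinos [Sk]. The main new observation is that a change of variables reduces (A4) to an abstract form of [P4, Proposition 3.3]. The configuration used for Theorem C is a symmetric version of the point–line–plane configuration of [P1, P4].

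## 2. Preliminaries

We work in $\mathfrak C^{\mathrm{eq}}$, where $\mathfrak C$ is a monster model of a stable theory. Parameter sets are small, and "definable" allows parameters. Let $G$ be a $\emptyset$-definable group. We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}y^{-1}xy$. The abstract derived subgroup of $H$ is $H'$.

We often use that $a\downarrow_C b$ implies $\operatorname{acl}(C,a)\cap\operatorname{acl}(C,b)=\operatorname{acl}(C)$. We also use the following standard facts; see [Po, Chapters 1 and 5] and [P2, Chapter 1].

**(S1)** (Baldwin–Saxl.) The intersection of a uniformly definable family of subgroups of $G$ is the intersection of finitely many of them. In particular, centralisers of arbitrary sets and normal cores of definable subgroups are definable.

**(S2)** A subgroup $H\le G$ that is type-definable over $B$ is an intersection of $B$-definable subgroups. Its connected component $H^0$ is connected, type-definable over $B$, of bounded index, and normalised by $N_G(H)$. A relatively definable subgroup of $H$ contains $H^0$ if and only if it has finite index.

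**(S3)** Let $H$ be connected and type-definable over $B$. It has a unique generic type over $B$, which is stationary. The global generic type $\mathfrak p_H$ is the only global type in $H$ invariant under left translation by $H$, and also the only one invariant under right translation. It is invariant under inversion and under conjugation by $N_G(H)$. Every element of $H$ is a product of two generics over any given set. If $L$ is a definable group and $X\subseteq L$ is a definable set in $\mathfrak p_{L^0}$, then finitely many left translates of $X$ cover $L$.

**(S4)** For $y\in G$, let $\mathfrak q$ be the global non-forking extension of $\operatorname{tp}(y/\operatorname{acl}(C))$. The stabiliser
$$\operatorname{St}(y/C)=\{h\in G:\mathfrak qh=\mathfrak q\}$$
is type-definable over $\operatorname{acl}(C)$. An element $h$ belongs to it if and only if, for some $y'$, both $y'$ and $y'h$ realise the restriction of $\mathfrak q$ to $\operatorname{acl}(C)\cup\{h\}$.

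These facts have the following consequence.

**(S5)** Let $H$ be connected and type-definable over $B$, let $y\in H$, and let $B\subseteq E\subseteq\operatorname{acl}(B,y)$. If $H\le\operatorname{St}(y/E)$, then $E\subseteq\operatorname{acl}(B)$.

Indeed, $y$ is then generic over $E$, so $y\downarrow_BE$.

A *generic tuple* of a connected group over $B$ is a tuple of independent generics over $B$. Replacing one entry $x$ by $gx^{\pm1}h$, where $g,h$ are words in the other entries, gives another generic tuple.

**Lemma 2.1.** *Let $H\le G$ be type-definable over $\emptyset$. Let $\mathfrak q$ be a global type in $G$, invariant under $\operatorname{Aut}(\mathfrak C)$ and under conjugation by $H$. If $\mathfrak q$ concentrates on a definable subgroup $K$, then it concentrates on a $\emptyset$-definable subgroup $N\le K$ normalised by $H$.*

*Proof.* The type $\mathfrak q$ concentrates on $\sigma(K)^h$ for all $\sigma\in\operatorname{Aut}(\mathfrak C)$ and $h\in H$. Let $N$ be the intersection of these groups. By (S1) it is a finite intersection, so $N$ is definable and $\mathfrak q$ concentrates on it. By construction, $N$ is $\operatorname{Aut}(\mathfrak C)$-invariant and normalised by $H$. ∎

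**Lemma 2.2.** *Let $H\le G$ be connected and type-definable over $B$. Let $g\in H$, let $y$ be generic in $H$ over $B\cup\{g\}$, and let*
$$E\subseteq\operatorname{acl}(B,y)\cap\operatorname{acl}(B,yg).$$
*Put $C=\operatorname{acl}(B\cup E)$.*

1. *If $g_1,g_2$ are independent realisations over $C$ of the non-forking extension of $\operatorname{tp}(g/\operatorname{acl}(B))$ to $C$, then $g_1g_2^{-1}\in\operatorname{St}(y/C)$.*
2. *If $g$ is generic over $B$ in a connected subgroup $A\le H$ type-definable over $B$, then $A\le\operatorname{St}(y/C)$.*

*Proof.* We may assume $B=\operatorname{acl}(B)$. Choose $g'\models\operatorname{tp}(g/B)$ independent from $(g,y)$ over $B$, and put
$$w=yg,\qquad t=gg'^{-1},\qquad y'=wg'^{-1}=yt.$$
Since $w$ is generic over $B\cup\{g\}$, we have $g\downarrow_Bw$. Also $g'\downarrow_Bw$. By stationarity, $g$ and $g'$ have the same type over $\operatorname{acl}(B,w)$, which contains $C$. Hence $y=wg^{-1}$ and $y'$ have the same type over $C$. In particular $C\subseteq\operatorname{acl}(B,y')$.

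Both $y$ and $y'=yt$ are generic over $B\cup\{g,g'\}$. So $(g,g')$ is independent over $B$ from each of $\operatorname{acl}(B,y)$ and $\operatorname{acl}(B,y')$, and both of these sets contain $C$. Thus $y\downarrow_Ct$ and $yt\downarrow_Ct$. By (S4), $t\in\operatorname{St}(y/C)$. Finally $(g,g')\downarrow_BC$, so $(g,g')$ and $(g_1,g_2)$ have the same type over $C$. This proves (1).

In (2), the element $g_1g_2^{-1}$ is generic in $A$ over $C$. So the stabiliser contains all generics of $A$ over $C$, and hence contains $A$. ∎

## 3. The commutator walk

In this section $R\le G$ is connected and type-definable over $\emptyset$. Generic tuples are tuples of generics of $R$.

**Definition.** $R$ is *aperiodic* if the following holds. Whenever $K\le G$ is definable and $z^k\in K$, where $k\ge1$ and $z$ is generic in $R$ over the parameters of $K$, we have $R\le K$.

The first lemma is the abstract form of [P4, Proposition 3.3].

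**Lemma 3.1.** *Let $R$ be aperiodic and let $(y,z)$ be a generic pair over $B$. Then*
$$\operatorname{acl}(B,y)\cap\operatorname{acl}(B,z,yzy^{-1})=\operatorname{acl}(B).$$

*Proof.* Let $E$ be the intersection and put $S=\operatorname{St}(y/E)$. Since $z\downarrow_By$ and $E\subseteq\operatorname{acl}(B,y)$, the element $z$ is generic over $E$, and $y\downarrow_Ez$. Hence $S=\operatorname{St}(y/E\cup\{z\})$.

Let $g$ be generic in $C_R(z)^0$ over $B\cup\{y,z\}$. Then $y$ is generic over $B\cup\{z,g\}$. Since $yzy^{-1}=(yg)z(yg)^{-1}$, we have
$$E\subseteq\operatorname{acl}(B,z,y)\cap\operatorname{acl}(B,z,yg).$$
Lemma 2.2(2), applied over $B\cup\{z\}$, gives $C_R(z)^0\le S$.

Let $K$ be any $E$-definable subgroup of $G$ containing $S$. By (S2), $K\cap C_R(z)$ has finite index in $C_R(z)$, so it contains a positive power of $z$. As $z$ is generic over $E$, aperiodicity gives $R\le K$. By (S2), $S$ is the intersection of these groups $K$, so $R\le S$. Now (S5) gives $E=\operatorname{acl}(B)$. ∎

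**Proposition 3.2.** *Let $R$ be aperiodic and let $(x,y,u,v)$ be a generic tuple over $B$. Then*
$$\operatorname{acl}(B,[x,y])\cap\operatorname{acl}(B,[x,y][u,v])=\operatorname{acl}(B).$$

*Proof.* Let $d$ lie in the intersection. Put
$$z=y^{-1}xy\cdot u^{-1}v^{-1}u,\qquad s=uy^{-1}.$$
Replacing first $v$ by $z$ and then $u$ by $s$ shows that $(x,y,s,z)$ is a generic tuple over $B$. Direct computation gives
$$[x,y][u,v]=x^{-1}zv,\qquad yzy^{-1}=xs^{-1}v^{-1}s.$$
The second identity expresses $v$ as a word in $x$, $s$ and $yzy^{-1}$. By the first, $[x,y][u,v]$ is therefore a word in $x$, $s$, $z$ and $yzy^{-1}$. Thus
$$d\in\operatorname{acl}(B,x,s,y)\cap\operatorname{acl}(B,x,s,z,yzy^{-1}).$$
Lemma 3.1, applied over $B\cup\{x,s\}$, gives $d\in\operatorname{acl}(B,x,s)$. We also have $d\in\operatorname{acl}(B,x,y)$, and $y$ is independent from $s$ over $B\cup\{x\}$. Hence $d\in\operatorname{acl}(B,x)$.

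The tuple $(yx,y,u,v)$ is also generic over $B$, and $[yx,y]=[x,y]$. The same argument applied to this tuple gives $d\in\operatorname{acl}(B,yx)$. Since $(x,yx)$ is a generic pair over $B$, we conclude that $d\in\operatorname{acl}(B)$. ∎

Geometrically, $z$ is a simple closed curve on the genus two surface with boundary word $[x,y][u,v]$. Multiplying $y$ on the right by an element of $C_R(z)$, with $x,s,z$ fixed, is a twist along that curve.

Let $H$ be the intersection of all $\emptyset$-definable subgroups of $G$ that contain $R'$. By (S2), $R'\le H\le R$. A *generic commutator over $C$* is the commutator of a generic pair over $C$. The generic commutators over $\emptyset$ realise a single stationary type, and those over $C$ realise its non-forking extension.

**Lemma 3.3.**

1. *Let $S\le G$ be type-definable over $C$. If $c_1c_2^{-1}\in S$ for two independent generic commutators $c_1,c_2$ over $C$, then $H\le S$.*
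2. *$H$ is connected.*

*Proof.* (1) By (S2) we may assume that $S$ is definable. Let $\mathfrak q$ be the image of $\mathfrak p_{R^4}$ under the map $(x,y,u,v)\mapsto[x,y][u,v]^{-1}$. It concentrates on $S$, and it is invariant under $\operatorname{Aut}(\mathfrak C)$ and under conjugation by $R$. By Lemma 2.1, it concentrates on a $\emptyset$-definable subgroup $N\le S$ normalised by $R$.

Any two independent generic commutators over $\emptyset$ therefore have the same image in $\bar R=R/(R\cap N)$. Comparing two arbitrary generic commutators with a third, independent from both, shows that they all have the same image $e$. For a generic triple $(x,w,y)$, the three commutators in the identity
$$[xw,y]=[x^w,y^w]\,[w,y]$$
are generic commutators. Hence $e=e^2$, so $e=1$.

Thus a generic $x$ commutes modulo $N$ with every generic over $x$, and so with every element of $R$. Since the generics generate $R$, the group $\bar R$ is abelian. So $R'\le N$, and therefore $H\le N\le S$.

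(2) Let $S$ be a subgroup of finite index in $H$, relatively definable over $C$. In an infinite independent sequence of generic commutators over $C$, two terms lie in the same right coset of $S$. By (1), $S=H$. ∎

Choose independent generics $x_1,y_1,x_2,y_2,\dots$ of $R$, and let $a_0$ be generic in $H$ over all of them. Put
$$c_i=[x_i,y_i],\qquad a_i=a_0c_1\cdots c_i.$$

**Theorem 3.4.** *Let $R$ be aperiodic and let $n\ge1$. At least one of the following holds.*

1. *The elements $a_0,\dots,a_n$ satisfy (A1)–(A4).*
2. *$R'=H$, and every element of $R'$ is a product of $2n$ commutators of elements of $R$.*

*Proof.* We first show that (A2)–(A4) always hold.

*(A2).* The tuple $(c_{i+1},\dots,c_n)$ is independent from $(a_0,\dots,a_i)$ over $\emptyset$, and hence over $a_i$. The elements $a_{i+1},\dots,a_n$ are definable over $a_i$ and this tuple.

*(A3).* Let $E=\operatorname{acl}(a_0)\cap\operatorname{acl}(a_1)$. Apply Lemma 2.2(1) in the connected group $H$, with $B=\emptyset$, $y=a_0$ and $g=c_1$. It shows that $\operatorname{St}(a_0/E)$ satisfies the hypothesis of Lemma 3.3(1) over $E$. Hence it contains $H$, and (S5) gives $E=\operatorname{acl}(\emptyset)$.

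*(A4).* Put $B=\{a_0,\dots,a_{i-1}\}$. The tuple $(x_i,y_i,x_{i+1},y_{i+1})$ is generic over $B$. Moreover
$$\operatorname{acl}(B,a_i)=\operatorname{acl}(B,c_i),\qquad\operatorname{acl}(B,a_{i+1})=\operatorname{acl}(B,c_ic_{i+1}).$$
So (A4) is Proposition 3.2.

Now suppose that (A1) fails. Then $a_0$ is generic in $H$ over $a_n$, so $a_0^{-1}a_n=c_1\cdots c_n$ is generic in $H$. All generics of $H$ have the same type, so each is a product of $n$ commutators of elements of $R$. Every element of $H$ is a product of two generics, which gives (2). ∎

## 4. Proof of Theorem B

Name the elements of $M$, so that "$\emptyset$-definable" means "$M$-definable". We first find a large aperiodic subgroup of $G$.

Let $\mathcal F$ be the set of subgroups $L$ for which there is a finite chain $G=G_0\ge\dots\ge G_r=L$ of $\emptyset$-definable normal subgroups of $G$ whose factors have generically finite exponent.

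For a subgroup $R\le G$ that is type-definable over $\emptyset$, put
$$\mathcal F_R=\{L\in\mathcal F:R\le L\}.$$
Call $R$ *accessible* if every definable set containing $R$ contains a member of $\mathcal F_R$. In that case $\mathcal F_R$ is directed downwards and has intersection $R$, so $R$ is normal in $G$.

**Lemma 4.1.** *$G$ has an accessible subgroup that is connected and aperiodic.*

*Proof.* The group $G$ is accessible. By compactness, a definable set containing the intersection of a chain of accessible subgroups contains a member of the chain. So that intersection is accessible. By Zorn's lemma there is a minimal accessible subgroup $R$.

**Claim.** *Let $N$ be a $\emptyset$-definable normal subgroup of $G$. Suppose that every $L_0\in\mathcal F_R$ contains some $L\in\mathcal F_R$ such that $L/(L\cap N)$ has generically finite exponent. Then $R\le N$.*

Let $X\supseteq R\cap N$ be definable. Then $X\cup(G\setminus N)$ contains $R$, so it contains some $L_0\in\mathcal F_R$. Take $L\le L_0$ as in the hypothesis. Then $L\cap N\in\mathcal F$ and $R\cap N\le L\cap N\subseteq X$. Hence $R\cap N$ is accessible, and minimality of $R$ proves the claim.

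*$R$ is connected.* The group $R^0$ is normal in $G$. By (S1) and (S2), it is an intersection of $\emptyset$-definable normal subgroups $N$ of $G$. For each such $N$, finitely many cosets of $N$ cover $R$. Their union is definable, so it contains a member of $\mathcal F_R$. Hence $L/(L\cap N)$ is finite for all sufficiently small $L\in\mathcal F_R$, and the claim gives $R\le N$. Thus $R=R^0$.

*$R$ is aperiodic.* Suppose that $K\le G$ is definable and that $\mathfrak p_R$ contains the formula $x^k\in K$, where $k\ge1$. The image of $\mathfrak p_R$ under $x\mapsto x^k$ is invariant under $\operatorname{Aut}(\mathfrak C)$ and under conjugation by $G$. Lemma 2.1 gives a $\emptyset$-definable normal subgroup $N$ of $G$ such that $N\le K$ and $\mathfrak p_R$ contains $x^k\in N$. It suffices to verify the hypothesis of the claim for $N$.

Suppose that it fails for some $L_0$. For $L\in\mathcal F_R$ with $L\le L_0$, let $Y_L$ be the set of global types that are invariant under left translation by $R$ and contain the formula
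$$x\in L\ \wedge\ x^k\notin N.$$
This set is closed. It contains $\mathfrak p_{L^0}$, because $R\le L^0$ and $L/(L\cap N)$ does not have generically finite exponent. The sets $Y_L$ are directed downwards, so by compactness they have a common member. This is a left $R$-invariant type concentrated on $R$, so it equals $\mathfrak p_R$ by (S3). But it contains $x^k\notin N$, a contradiction. ∎

*Proof of Theorem B.* Take $R$ as in Lemma 4.1. Since the theory is not $n$-ample, alternative (2) of Theorem 3.4 holds. So $R'$ is type-definable over $\emptyset$ and normal in $G$. It is contained in the definable set $X$ of products of $2n$ commutators of elements of $G$.

By (S1), (S2) and compactness, there is a $\emptyset$-definable normal subgroup $D_0$ of $G$ with $R'\le D_0\subseteq X$. We have $[g,h]\in D_0$ for all $g,h\in R$. By compactness, the same holds for all $g,h$ in some $L\in\mathcal F_R$. Take a chain $G=G_0\ge\dots\ge G_r=L$ witnessing $L\in\mathcal F$, and put $D=D_0\cap L$. ∎

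## 5. Proof of Theorem A

A *homogeneous quasimorphism* on a group $\Gamma$ is a map $\varphi:\Gamma\to\mathbb R$ such that $|\varphi(gh)-\varphi(g)-\varphi(h)|$ is bounded and $\varphi(g^k)=k\varphi(g)$ for all $k\in\mathbb Z$. Such a map vanishes on torsion elements and is bounded on the set of commutators. It vanishes on every subgroup on which it is bounded.

The following known fact is our only input from geometric group theory. See [FW] for related results on quasimorphisms.

**Fact 5.1.** *Let $N$ be an infinite normal subgroup of an acylindrically hyperbolic group $\Gamma$.*

1. *$N$ contains a non-abelian free subgroup.*
2. *Some homogeneous quasimorphism on $\Gamma$ does not vanish on $N$.*

*Derivation from the literature.* The group $N$ is acylindrically hyperbolic [Os, Corollary 1.5], and such groups contain non-abelian free subgroups [DGO]. This gives (1).

For (2), $\Gamma$ has a largest finite normal subgroup, and the quotient by it is acylindrically hyperbolic [DGO; Hu, §5]. So we may assume that $\Gamma$ has no non-trivial finite normal subgroup. By [Os, Theorem 1.2], $\Gamma$ acts acylindrically and non-elementarily on a hyperbolic Cayley graph. The infinite normal subgroup $N$ also acts non-elementarily [Os, §7].

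We use two results from [Hu, §5] about a non-elementary subgroup $N$ in this situation. First, there is a largest finite subgroup of $\Gamma$ normalised by $N$. Second, if that finite subgroup is trivial, then $N$ contains an element $f$ of infinite order such that $\langle f\rangle$ is hyperbolically embedded in $\Gamma$. In our case the finite subgroup is normal in $\Gamma$, because $N$ is. So it is trivial, and $f$ exists.

By [HO, Theorem 1.4], every antisymmetric quasimorphism on a hyperbolically embedded subgroup extends to a quasimorphism on the whole group. Extend $f^k\mapsto k$ to $\Gamma$ and homogenise. The resulting map takes the value 1 at $f$. ∎

*Proof of Theorem A.* Let $\pi:G(M)\to\Gamma$ be a surjection onto an acylindrically hyperbolic group. Suppose that $\operatorname{Th}(M)$ is not $n$-ample, and take the subgroups given by Theorem B. Put $\Gamma_i=\pi(G_i(M))$ and $\Lambda=\pi(D(M))$. These are normal subgroups of $\Gamma$.

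We show by induction that each $\Gamma_i$ is infinite. This holds for $\Gamma_0=\Gamma$. Suppose that $\Gamma_i$ is infinite and $\Gamma_{i+1}$ is finite. By (S3), for some $k\ge1$, finitely many left translates of
$$Y=\{g\in G_i:g^k\in G_{i+1}\}$$
cover $G_i$. This is a first-order statement over $M$, so it holds in $M$. All elements of $\pi(Y(M))$ have finite order, so $\Gamma_i$ is covered by finitely many translates of a set of torsion elements. Every homogeneous quasimorphism on $\Gamma$ is then bounded on $\Gamma_i$, and hence vanishes there. This contradicts Fact 5.1(2).

So $\Gamma_r$ is infinite, and by Fact 5.1(1) it contains a non-abelian free group. Since $\Gamma_r/\Lambda$ is abelian, $\Lambda$ is infinite. Condition (3) of Theorem B is first-order, so every element of $\Lambda$ is a product of $2n$ commutators of $\Gamma$. Every homogeneous quasimorphism on $\Gamma$ is therefore bounded on $\Lambda$, and hence vanishes there. This again contradicts Fact 5.1(2). ∎

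**Remark 5.2.** Neither the group $R$ of Lemma 4.1 nor the walk $(a_i)$ depends on $n$, and the argument above excludes alternative (2) of Theorem 3.4 for every $n$. So a single infinite sequence of elements of $G(\mathfrak C)$ witnesses $n$-ampleness over $M$ for all $n$.

## 6. Proof of Theorem C

We use the following form of CM-triviality. It is one of the equivalent conditions in [Hr]; see also condition (II) in [P4, §3].

**(CM)** If $a\downarrow_xb$, then $a\downarrow_Eb$, where $E=\operatorname{acl}(a,b)\cap\operatorname{acl}(x)$.

For completeness, we derive it from the definition by canonical bases. That definition says: if $U\subseteq V$ are algebraically closed and $\operatorname{acl}(U,b)\cap V=U$, then $\operatorname{Cb}(b/U)\subseteq\operatorname{acl}(\operatorname{Cb}(b/V))$. Take $V=\operatorname{acl}(a,x)$ and $U=V\cap\operatorname{acl}(a,b)$. Since $\operatorname{Cb}(b/V)\subseteq\operatorname{acl}(x)$, we get $\operatorname{Cb}(b/U)\subseteq U\cap\operatorname{acl}(x)=E$. As $U$ contains $a$, this gives $a\downarrow_Eb$.

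*Proof of part (1).* Name parameters for $G$, $A_1$ and $A_2$. Both subgroups are connected, so they lie in $G^0$. Put $P=(G^0)^4$. For $y=(y_1,y_2,y_3,y_4)\in P$, define
$$\alpha(y)=(y_1y_3^{-1},\,y_2y_4^{-1}),\qquad\beta(y)=(y_1y_2^{-1},\,y_3y_4^{-1}).$$
If $(a_1,a_2)=\alpha(y)$ and $(b_1,b_2)=\beta(y)$, then
$$b_1a_2=a_1b_2,\tag{$*$}$$
since both sides equal $y_1y_4^{-1}$.

Consider
$$\Delta=\{(g,g,g,g):g\in G^0\},\qquad J=\{(st,s,t,1):s\in A_1,\ t\in A_2\}.$$
Since $A_1$ and $A_2$ commute, $J$ is a subgroup of $P$, definably isomorphic to $A_1\times A_2$. Both $\Delta$ and $J$ are connected.

*Step 1: applying (CM).* Choose independent generics $x\in P$, $s\in A_1$ and $t\in A_2$. Put $h=(st,s,t,1)$ and $y=xh$. Then $h$ is generic in $J$, and $y$ is generic in $P$ over $h$. Using $st=ts$, we compute
$$a:=\alpha(y)=(x_1sx_3^{-1},\,x_2sx_4^{-1}),\qquad b:=\beta(y)=(x_1tx_2^{-1},\,x_3tx_4^{-1}).$$
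Since $s\downarrow_xt$, we have $a\downarrow_xb$. By (CM), $a\downarrow_Eb$, where $E=\operatorname{acl}(a,b)\cap\operatorname{acl}(x)$.

*Step 2: the stabiliser.* Let $S=\operatorname{St}(y/E)$, computed in $G^4$. We have
$$E\subseteq\operatorname{acl}(y)\cap\operatorname{acl}(yh^{-1}),$$
so Lemma 2.2(2) gives $J\le S$.

Let $\delta$ be generic in $\Delta$ over $y$. Then $\alpha(y\delta)=a$ and $\beta(y\delta)=b$, so
$$E\subseteq\operatorname{acl}(y)\cap\operatorname{acl}(y\delta).$$
Lemma 2.2(2) now gives $\Delta\le S$.

*Step 3: conclusion.* Let $\sigma\in A_1$, $\tau\in A_2$ and $g\in G^0$ be arbitrary, and put $w=[\sigma^g,\tau]$. By Step 2, $S$ contains $(\sigma^g,\sigma^g,1,1)$ and $(\tau,1,\tau,1)$. It therefore contains their commutator $(w,1,1,1)$.

By (S4), there is $y'$ such that both $y'$ and $y''=y'\cdot(w,1,1,1)$ realise $\operatorname{tp}(y/E)$. Put $b'=\beta(y')$ and $b''=\beta(y'')$. Both realise $\operatorname{tp}(b/E)$, and $b_2'=b_2''$.

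Choose $a'\models\operatorname{tp}(a/E)$ independent from $(b',b'')$ over $E$. The set $E$ is algebraically closed and $a\downarrow_Eb$. By stationarity, $(a',b')$ and $(a',b'')$ both have the same type as $(a,b)$, so both satisfy $(*)$. Since $b_2'=b_2''$, it follows that $b_1'=b_1''$. That is,
$$y_1'(y_2')^{-1}=y_1'w(y_2')^{-1}.$$
Hence $w=1$. ∎

For part (2) we use the theorem that the Fitting subgroup of a type-definable group in a stable theory is relatively definable and nilpotent [W1, PW].

*Proof of part (2).* We first note the following.

**(†)** *In any definable group $L$, every connected abelian type-definable subgroup $A$ is contained in $\operatorname{Fit}(L)$.*

Indeed, by part (1) with $A_1=A_2=A$, the $L^0$-conjugates of $A$ generate an abelian normal subgroup of $L^0$. So $A\le\operatorname{Fit}(L^0)$. The latter group is nilpotent and normal in $L$, which proves (†).

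Put $F=\operatorname{Fit}(G)$ and $Q=G/F$. Suppose that $Q$ has an infinite abelian subgroup. Its double centraliser is an infinite definable abelian subgroup, whose connected component lies in $\operatorname{Fit}(Q)$ by (†). Hence $N=\operatorname{Fit}(Q)^0$ is an infinite connected nilpotent normal subgroup of $Q$.

The centre $Z(N)$ is infinite. Otherwise every element of the second centre $Z_2(N)$ would have finitely many $N$-conjugates, and would be central by connectedness. Then $Z_2(N)=Z(N)$, so the nilpotent group $N$ would equal its finite centre. Thus $W=Z(N)^0$ is a non-trivial connected abelian normal subgroup of $Q$.

Let $1=Z_0\le\dots\le Z_c=F$ be the upper central series of $F$, and put
$$V=\prod_{j<c}Z_{j+1}/Z_j.$$
Since $F$ acts trivially on each factor, conjugation induces a definable action of $Q$ on the abelian group $V$. The Fitting subgroup of the definable group $V\rtimes Q$ contains $V$, and by (†) it contains $W$. So $V\rtimes W$ is nilpotent, say of class at most $m$.

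Let $\widetilde W$ be the preimage of $W$ in $G$. Then $[\widetilde W,\widetilde W]\le F$, and
$$[Z_{j+1},\underbrace{\widetilde W,\dots,\widetilde W}_{m}]\le Z_j\qquad\text{for all }j<c.$$
Hence $\widetilde W$ is a nilpotent normal subgroup of $G$ that properly contains $F$. This is a contradiction.

So $Q$ has no infinite abelian subgroup. In particular, all its elements in the monster model have finite order. By compactness, $Q$ has finite exponent. ∎

## 7. Limits of the results

The factors of generically finite exponent cannot be omitted from Theorem B. For an odd prime $p$, the free nilpotent group of class 2 and exponent $p$ on infinitely many generators is $\omega$-stable and CM-trivial [Ba]. Its commutator width is infinite, because alternating tensors have unbounded rank.

Theorem B gives no information about groups of finite commutator width. In particular, we do not decide whether every infinite simple group of finite Morley rank is 3-ample.
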